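\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{remark}[defn]{Remark}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\ind{{\mathbb I}}
\def\one{{\mathbf 1}}
\def\MW{{\mathcal W}}
\def\MI{{\mathcal I}}
\def\MH{{\mathcal H}}
\def\ML{{\mathcal L}}
\def\MN{{\mathcal N}}
\def\MP{{\mathcal P}}
\def\MZ{{\mathcal Z}}
\def\ve{\varepsilon}
\def\lan{\langle}
\def\ran{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title[Maximum Weight Policies in Heavy Traffic]{On Heavy Traffic Limits and Optimality of Maximum Weight Policies for Input-Queued Switches}
\author{Claude}
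\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an $N\times N$ input-queued switch, with all ports heavily loaded, under the maximum weight policy with exponent $\alpha$. The workload has been conjectured to converge to an obliquely reflected Brownian motion in a cone, but this was known only for $\alpha=1$, when the cone is polyhedral. We prove the conjecture for every $\alpha>0$. It has also been conjectured that performance improves as $\alpha$ decreases. For symmetric traffic, we show that the heavy traffic limit of the stationary mean queue length is strictly increasing in $\alpha\in(0,1]$, and that as $\alpha\downarrow0$ it tends to the minimum over all nonanticipating policies. In particular, the usual maximum weight policy is not optimal in heavy traffic. The first proof describes the constrained process by one-sided inequalities for test functions, from which the constraining term is recovered afterwards.
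\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

An $N\times N$ input-queued switch has one queue for each pair of an input port and an output port. In each time slot it serves the queues along one permutation. The maximum weight policy with exponent $\alpha>0$, or MW-$\alpha$, picks a permutation that maximizes the sum of the $\alpha$th powers of the queue lengths served. We consider two questions about the regime in which all $2N$ ports are heavily loaded.

The first is to identify the diffusion limit. Shah and Wischik \cite{SW12} proved a multiplicative state space collapse, which confines the workload to a cone $\MW_\alpha$ of dimension $2N-1$. For $\alpha=1$ the cone is polyhedral, and Kang and Williams \cite{KW12} proved convergence to a semimartingale reflecting Brownian motion. For $\alpha\neq1$ the corresponding statement has remained a conjecture; see \cite{KW12} and the discussion in \cite[Section 1]{CK1}.

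The main obstacle is uniqueness in law of the proposed limit. Uniqueness is known in polyhedra \cite{TW93,DW95}, in smooth cones \cite{KwW91}, in domains with one singular point \cite{CK1}, in the plane \cite{CK2}, and under the geometric condition of \cite{DI93}. Costantini \cite{Cos23} gave sufficient conditions in piecewise smooth cones and verified them for a bandwidth sharing example. To our knowledge, none of these results covers $\MW_\alpha$. This cone has $N^2$ curved faces. When $\alpha<1$ some of them meet tangentially, and when $\alpha>1$ and $N\geq3$ even the tangent cones along edges can fail to be polyhedral. Theorem \ref{th-limit} proves the conjecture for all $\alpha$ and $N$.

The second question is how to choose $\alpha$. On the basis of simulations, Keslassy and McKeown \cite{KM01} conjectured that the mean delay decreases as $\alpha$ decreases. Shah and Wischik \cite{SW06,SW12} supported this at the level of fluid models and proposed the limit $\alpha\downarrow0$ as an optimal policy. For independent arrivals with variances $\sigma_{ij}^2$, Maguluri and Srikant \cite{MS16} showed that the scaled stationary mean queue length under MW-$1$ tends to $(1-\frac1{2N})\sum\sigma_{ij}^2$, and that no policy does better than $\frac12\sum\sigma_{ij}^2$. This leaves a gap of a factor $2-1/N$. An optimal policy is known for the symmetric $2\times2$ switch \cite{LMSSW}. For symmetric traffic and every $N$, Theorem \ref{th-opt} shows that the heavy traffic cost is strictly increasing on $(0,1]$ and that its limit at zero is optimal among all policies.

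Our proof of uniqueness uses an idea of Kang and Ramanan \cite{KR17}, which builds on \cite{SV71}. A reflected diffusion can be specified by submartingale inequalities alone. The constraining term can then be recovered by comparing all test functions with a single one whose oblique derivative is strictly positive. For the switch, that function is the total queue length.

This idea describes the possible limits by a family of laws that is stable under conditioning and concatenation, so that the best and worst solutions satisfy a dynamic programming principle. A blow-up argument shows that they agree. For optimality, we note that the sums of the $k$ largest port workloads satisfy one-sided inequalities under \emph{every} policy. We show that when $\alpha\leq1$, MW-$\alpha$ gives the least solution of these inequalities in $\MW_\alpha$. Both arguments use the fact that, for every $\alpha$, idleness in the limit is incurred only by a least loaded input and a least loaded output.

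Several other ideas are borrowed. The contraction argument at a vertex is a form of the ergodic argument of \cite{BP87,KwW91,CK1}. The upper Harnack bound follows the iteration of \cite{CFMS}, and the passage from a Liouville theorem to regularity follows \cite{Ser15}. The limit theorem uses the scheme of \cite{Bra98,KW07} and the Lyapunov function of \cite{SW12}. Comparison of sorted queue lengths is classical \cite{Win77}, as is the minimality of the reflection map in an orthant \cite{Rei84}.

\subsection{Outline of the Paper}

Section \ref{sec-model} introduces the switch and a class of reflected diffusions, and Section \ref{sec-main} states the results. Section \ref{sec-geom} studies the workload cone. Uniqueness in law is proved in Section \ref{sec-uniq}, the limit theorem in Section \ref{sec-limit}, and optimality in Section \ref{sec-opt}. Two lemmas are proved in the Appendices.

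\subsection{Common Notation}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the $\ell^1$ norm. The open ball of radius $\rho$ about $x$ is $B_\rho(x)$, and $A^\circ$ is the interior of $A$. Powers of matrices are taken entrywise, with $t^\alpha\doteq-|t|^\alpha$ for $t<0$. A matrix is \emph{additive} if its entries have the form $a_i+b_j$. For finite nonempty sets $I,J$, let
\[
\HH_{IJ}\doteq\Big\{w=(r,c)\in\R^I\times\R^J:\ \sum_ir_i=\sum_jc_j\Big\},\qquad s(w)\doteq\sum_ir_i .
\]
Set $\xi_{ij}\doteq(e_i,e_j)$, and let $\bar\xi_{IJ}$ be the average of these vectors over $I\times J$. For a matrix $q$, the vector $Mq\doteq\sum q_{ij}\xi_{ij}$ lists its row and column sums. The sets of indices at which $r$ and $c$ are minimal are denoted by $I(w)$ and $J(w)$. When $I=J=\{1,\dots,N\}$ we drop the index sets and write $\one\doteq(1,\dots,1)\in\HH$. The positive constants $C$ and $c_0$ may change from line to line.

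\section{The Switch and a Class of Reflected Diffusions}\label{sec-model}

\subsection{The Input-Queued Switch}

Fix $N\geq2$. The matrix of queue lengths evolves by
\begin{equation}\label{dyn}
Q(t+1)=Q(t)-S(t)+U(t)+A(t+1),\qquad U_{ij}(t)\doteq S_{ij}(t)\ind_{\{Q_{ij}(t)=0\}} .
\end{equation}
Here $S(t)$ is a permutation matrix, and the $A(t)$ are i.i.d.\ matrices with nonnegative integer entries. All policies are \emph{nonanticipating}: $Q,S,A$ are adapted to a filtration $\{\mathcal F_t\}$, and $A(t+1)$ is independent of $\mathcal F_t$. Under MW-$\alpha$, the matrix $S(t)$ maximizes $\lan Q(t)^\alpha,S\ran$. The \emph{workload} is $MQ(t)$. We consider a sequence of switches indexed by $n$.

\begin{assumption}[{\bf Heavy Traffic}]\label{as-ht}
The variables $|A^n(1)|^2$ are uniformly integrable. The means $\lambda^n\doteq\E A^n(1)$ converge to a doubly stochastic matrix $\lambda$ with positive entries, and $n(M\lambda^n-\one)\to\mu\in\HH$. The covariance of $MA^n(1)$ converges to a covariance $\Sigma$ that is nondegenerate on $\HH$.
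\end{assumption}

For $w\in\HH_{IJ}$, let $q_\alpha(w)$ minimize $\sum|q_{ij}|^{1+\alpha}$ over real matrices with $Mq=w$. By strict convexity, it is the only matrix with $Mq=w$ for which $q^\alpha$ is additive. Define
\[
\MW_\alpha^{IJ}\doteq\{w\in\HH_{IJ}:q_\alpha(w)\geq0\},\qquad \MI_\alpha\doteq\{q\in\R_+^{N\times N}:q^\alpha\text{ is additive}\}.
\]
Thus $\MW_\alpha=M\MI_\alpha$.

\begin{lemma}\label{lem-lift}
Every entry of $q_\alpha(w)-q_\alpha(w')$ is at most $\|w-w'\|$ in absolute value. The minimal entries of $q_\alpha(w)$ are those indexed by $I(w)\times J(w)$, and $\partial\MW^{IJ}_\alpha=\{\min q_\alpha=0\}$.
\end{lemma}

\begin{proof}
Regard $q_\alpha(w)-q_\alpha(w')$ as a flow from rows to columns on the complete bipartite graph. It has the sign pattern of an additive matrix $(a_i+b_j)$, so it runs from higher to lower values of the potential $(a,-b)$. It therefore has no cycles and is a sum of paths from sources to sinks. This gives the bound. Consequently $w\mapsto q_\alpha(w)^\alpha$ is a homeomorphism onto the additive matrices, which identifies the boundary. Finally, if $q_\alpha(w)^\alpha=(a_i+b_j)$, then $r_i=\sum_j(a_i+b_j)^{1/\alpha}$. So the $r_i$ are ordered as the $a_i$ are, and likewise for columns.
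\end{proof}

\subsection{A Class of Domains}

We need a class that contains $\MW_\alpha$ and is closed under blow-up. Consider points $x=(r,c,y)\in\HH_{IJ}\times\R^m$, with $s$, $I(\cdot)$ and $J(\cdot)$ depending only on $(r,c)$. For $t\geq0$, define the \emph{filling map}
\[
\Phi_t(x)\doteq(r\vee a,\ c\vee b,\ y),
\]
where the levels $a,b\in\R$ are chosen so that the sums of $r$ and of $c$ both increase by $t$. This is the gradient flow of the convex function $-\min r-\min c$. Hence $\Phi_t$ is $1$-Lipschitz, and $|\Phi_t(x)-x|\leq\sqrt2\,t$.

\begin{defn}[{\bf Admissible Domain}]\label{def-adm}
A set $D=D'\times\R^m$, with $D'\subsetneq\HH_{IJ}$, is admissible if the following two properties hold.
\begin{enumerate}
\item[1.] Either $D'=\MW_\alpha^{IJ}$ for some $\alpha>0$, or $D'=\{\psi\geq0\}$, where $\psi=\beta_1\min r+\beta_2\min c+\ell$ is positive somewhere, $\beta_1,\beta_2\geq0$, and $\ell$ is linear.
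\item[2.] There exists $\kappa\in(0,1)$ such that
\begin{equation}\label{fill}
B_{\kappa t}(\Phi_t(x))\subset D,\qquad x\in D,\ t>0 .
\end{equation}
\end{enumerate}
The faces of $D$ are $F_{ij}\doteq\{x\in\partial D:i\in I(x),\,j\in J(x)\}$. The depth of $x$ is $|I(x)|+|J(x)|$ if $x\in\partial D$, and zero if $x\in D^\circ$.
\end{defn}

Proposition \ref{prop-adm} below shows that $\MW_\alpha$ is admissible. By Lemma \ref{lem-lift}, its face $F_{ij}$ is the set on which queue $(i,j)$ is empty.

In any admissible domain, the set $D^{(k)}$ of points of depth at most $k$ is relatively open. By \eqref{fill}, we have $\bar\xi_{IJ}\in(D')^\circ$ and $-\bar\xi_{IJ}\notin D'$. So the points of depth $|I|+|J|$ are exactly those of $\{0\}\times\R^m$. If $|I|+|J|\geq3$, then $D'$ meets each sphere about the origin in a connected set, because $D'$ is the image of a solid convex cone under a homogeneous homeomorphism.

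\begin{lemma}[{\bf Tangent Cones}]\label{lem-tan}
Let $D$ be admissible, $x_0\in\partial D$, $I_0=I(x_0)$ and $J_0=J(x_0)$. The subspace $\HH_{I_0J_0}$ has a complement $\MN$ whose elements have $r$ constant on $I_0$ and $c$ constant on $J_0$, and there is an admissible $T'\subset\HH_{I_0J_0}$ such that
\[
(D-x_0)/\rho\to T\doteq T'+\MN\qquad\text{as }\rho\downarrow0 .
\]
The convergence means that each compact subset of $T^\circ$ eventually lies inside $(D-x_0)/\rho$, and each compact subset of $T^c$ eventually lies outside it.
\end{lemma}

The proof is in Appendix \ref{ap-tan}. We identify $T$ with the admissible domain $T'\times\MN$.

\subsection{The Submartingale Problem}

Fix an admissible $D$, a drift $\mu$ and a nondegenerate covariance $\Sigma$. Let $\ML f\doteq\lan\mu,\nabla f\ran+\frac12\operatorname{tr}(\Sigma\nabla^2f)$.

\begin{defn}[{\bf Weak Solution}]\label{def-weak}
A continuous adapted $D$-valued process $Z$ is a weak solution if
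\begin{equation}\label{sder}
Z=Z(0)+X+\sum_{i,j}\xi_{ij}Y_{ij}.
\end{equation}
Here $X$ is a $(\mu,\Sigma)$ Brownian motion for the given filtration, with $X(0)=0$. Each $Y_{ij}$ is continuous, adapted and nondecreasing, starts at zero, and increases only when $Z\in F_{ij}$.
\end{defn}

\begin{defn}[{\bf Submartingale Problem}]
Let $\MH$ be the set of $\mathcal C^2$ functions $f$ with $\lan\xi_{ij},\nabla f\ran\geq0$ on $F_{ij}$ for all $i,j$. Let $\MP(x)$ be the set of laws of continuous $D$-valued paths $Z$ from $x$ under which $f(Z(t))-\int_0^t\ML f(Z(u))\,du$ is a local submartingale for every $f\in\MH$.
\end{defn}

Since $D$ need not be piecewise $\mathcal C^2$, the theorem of \cite{KR17} does not apply directly. We follow its strategy, with a shortcut for the quadratic variation.

\begin{prop}\label{prop-equiv}
The set $\MP(x)$ consists of the laws of the weak solutions started at $x$.
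\end{prop}

\begin{proof}
One inclusion is It\^o's formula. For the other, note that $\lan\xi_{ij},\nabla s\ran=1$. Hence $f+Cs\in\MH$ for large $C$ whenever $f\in\mathcal C^2$ has bounded gradient. Taking $f$ linear gives a decomposition $Z=x+\mu t+B+K$, where $B$ is a continuous local martingale and $K$ has finite variation. With $\Delta(t)\doteq\lan B\ran(t)-\Sigma t$, It\^o's formula and the Doob--Meyer theorem give
\begin{equation}\label{pos}
\lan\nabla f(Z),dK\ran+\tfrac12\operatorname{tr}\big(\nabla^2f(Z)\,d\Delta\big)\geq0,\qquad f\in\MH .
\end{equation}
For a unit vector $v$, apply this to $2s\pm\ve\sin(\lan v,\cdot\ran/\ve)$ and $2s\pm\ve\cos(\lan v,\cdot\ran/\ve)$. Since $|\sin|+|\cos|\geq1$, the total variation of $\lan v,\Delta v\ran$ is at most $C\ve$ times that of $K$. Thus $\Delta=0$, and $B$ is a Brownian motion.

Write $K=(K^r,K^c,K^y)$. Linear test functions in \eqref{pos} show that $K^y=0$ and that all $K^r_i$ and $K^c_j$ are nondecreasing. Test functions supported in $D^\circ$ show that $K$ moves only when $Z\in\partial D$.

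Next fix $i\neq k$ and rationals $a<a'$. Let $\varphi_1$ be smooth, zero on $(-\infty,0]$, with $\varphi_1'>0$ on $(0,\infty)$. Let $\varphi_2$ be smooth and nondecreasing, with $\varphi_2(t)\geq t$ everywhere and $\varphi_2=a'$ on $(-\infty,a]$. Then $-\varphi_1(r_i-\varphi_2(r_k))\in\MH$, so $dK_i^r=0$ on $\{r_k<a,\,r_i>a'\}$. Hence $K_i^r$ increases only when $i\in I(Z)$, and the same argument applies to columns. With $L\doteq s(K)$, the choice $dY_{ij}\doteq(dK_i^r/dL)(dK_j^c/dL)\,dL$ gives \eqref{sder}.
\end{proof}

\begin{lemma}[{\bf Oscillation Inequality}]\label{lem-osc}
Let $Z$, $X$ and $Y_{ij}$ be any continuous paths that satisfy \eqref{sder}, with $Y_{ij}$ nondecreasing from zero. Let $\delta\geq0$, $L\doteq\sum Y_{ij}$ and $\omega(t)\doteq\delta+\sup_{[0,t]}|X|$.
\begin{enumerate}
\item[1.] If $Y_{ij}$ increases only when $r_i\leq\min r+2\delta$ and $c_j\leq\min c+2\delta$, then $|Z(t)-\Phi_{L(t)}(Z(0))|\leq C\omega(t)$.
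\item[2.] If $Z$ stays within $\delta$ of $D$, and $Y_{ij}$ increases only when $Z$ is within $\delta$ of $F_{ij}$, then $L(t)\leq C\omega(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tilde r_i\doteq r_i(0)+\sum_jY_{ij}(t)$ and $a\doteq\min\tilde r$. If $\tilde r_i>r_i(0)$, consider the last time up to $t$ at which $\sum_jY_{ij}$ increases. Comparing rows at that time gives $\tilde r_i\leq a+C\omega(t)$. Therefore
\[
r(0)\vee a\leq\tilde r\leq r(0)\vee(a+C\omega(t)).
\]
The row part of $\Phi_{L(t)}(Z(0))$ has the same sum as $\tilde r$, so it lies between the same two vectors. Together with the same bound for columns, this proves part 1.

For part 2 we may assume that $t$ is a point of increase of $L$. Let $x\in D$ be within $\delta$ of $Z(0)$. By part 1, $\Phi_{L(t)}(x)$ is within $C\omega(t)$ of $\partial D$. Now apply \eqref{fill}.
\end{proof}

\begin{remark}\label{rem-compact}
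{\em Suppose a sequence of processes satisfies the hypotheses of part 2 with $\delta\to0$, with tight initial values, and with driving processes that converge to a Brownian motion. Applying the lemma on subintervals shows that the sequence is tight. Every limit satisfies \eqref{sder} with the required support conditions. It is a weak solution if the future increments of the driving processes are independent of the past, up to a vanishing time lag. In particular, $\bigcup_{|x|\leq R}\MP(x)$ is compact and $\MP$ has a closed graph.

This also gives existence. On a fine time grid, add the increment of $X$, and then apply $\Phi_t$ with the least $t\geq0$ that returns the point to $D$. By \eqref{fill}, this $t$ is at most $1/\kappa$ times the size of the increment. So the linear interpolations satisfy part 2 with $\delta\to0$.}
\end{remark}

\section{Main Results}\label{sec-main}

Let $\hat Q^n(t)\doteq Q^n(n^2t)/n$, interpolated linearly.

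\begin{theorem}\label{th-limit}
Let $\alpha>0$, let Assumption \ref{as-ht} hold, and let each switch use MW-$\alpha$. Suppose $\hat Q^n(0)$ converges in law to an $\MI_\alpha$-valued random matrix $q^0$. Then
\[
(M\hat Q^n,\hat Q^n)\Rightarrow(W,q_\alpha(W))
\]
for the topology of locally uniform convergence. Here $W$ is the weak solution in $\MW_\alpha$, unique in law, with drift $\mu$, covariance $\Sigma$ and initial value $Mq^0$.
\end{theorem}

\begin{assumption}[{\bf Symmetric Traffic}]\label{as-sym}
The arrivals are bounded uniformly in $n$. The law of $A^n(1)$ is invariant under permutations of the rows and under permutations of the columns, and $\lambda^n_{ij}=(1-1/n)/N$.
\end{assumption}

Independent Bernoulli arrivals with these means satisfy both assumptions. With a fixed rule for ties, MW-$\alpha$ defines a Markov chain. Under Assumption \ref{as-sym} it has a stationary distribution, by Foster's criterion applied to $\sum q_{ij}^{1+\alpha}$. Let $\bar Q^{n,\alpha}$ have any such distribution. By Little's law, $\E\|\bar Q^{n,\alpha}\|$ is proportional to the mean delay.

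\begin{theorem}\label{th-opt}
Under Assumptions \ref{as-ht} and \ref{as-sym}, there is a function $\gamma:[0,1]\to[0,\infty)$, depending only on $N$ and $\Sigma$, with the following properties.
\begin{enumerate}
\item[1.] If $0<\alpha\leq1$, then $n^{-1}\E\|\bar Q^{n,\alpha}\|\to\gamma(\alpha)$. If $\alpha>1$, then $\liminf_nn^{-1}\E\|\bar Q^{n,\alpha}\|\geq\gamma(1)$.
\item[2.] The function $\gamma$ is strictly increasing, and $\gamma(\alpha)\to\gamma(0)$ as $\alpha\downarrow0$.
\item[3.] For every sequence of nonanticipating policies and initial states,
\[
\liminf_{n\to\infty}\ \liminf_{t\to\infty}\ n^{-1}\E\|Q^n(t)\|\geq\gamma(0).
\]
\end{enumerate}
\end{theorem}

The function $\gamma$ is given in \eqref{def-gamma}. The main step toward Theorem \ref{th-limit} is the following result.

\begin{theorem}\label{th-uniq}
For every admissible domain $D$, every drift and every nondegenerate covariance, the set $\MP(x)$ has exactly one element for each $x\in D$.
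\end{theorem}

\begin{corollary}
Under Assumptions \ref{as-ht} and \ref{as-sym}, no fixed exponent is optimal in heavy traffic. There are exponents $\alpha_n\downarrow0$ such that MW-$\alpha_n$ is optimal among all nonanticipating policies, in the sense that $n^{-1}\E\|\bar Q^{n,\alpha_n}\|\to\gamma(0)$.
\end{corollary}

\begin{proof}
This follows from Theorem \ref{th-opt} and a diagonal argument.
\end{proof}

\begin{remark}
{\em Theorem \ref{th-limit} needs no symmetry. Theorem \ref{th-opt} does not compare two exponents that both exceed $1$, and it makes no claim about asymmetric traffic or about a fixed load.}
\end{remark}

\section{Geometry of the Workload Cone}\label{sec-geom}

Let $w\in\MW_\alpha^\circ$, $q=q_\alpha(w)$ and $q^\alpha=(a_k+b_l)$. Label the ports so that $a_1\leq\dots\leq a_N$ and $b_1\leq\dots\leq b_N$. For fixed $\alpha$,
\[
dq_{kl}=g_{kl}(da_k+db_l),\qquad g_{kl}\doteq\alpha^{-1}(a_k+b_l)^{1/\alpha-1}.
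\]
We regard the $g_{kl}$ as conductances on the complete bipartite graph. The network is connected, so by the implicit function theorem $q$ is smooth in $(\alpha,w)$ near the given point.

Let $G_k$ and $H_l$ be the row and column potentials of a unit current from row $1$ to column $1$. This means that $f_{kl}\doteq g_{kl}(G_k-H_l)$ satisfies $Mf=\xi_{11}$. Evaluating $\sum f_{kl}(da_k+db_l)$ in two ways gives
\begin{equation}\label{recip}
d(a_1+b_1)=\sum_kG_k\,dr_k-\sum_lH_l\,dc_l .
\end{equation}

\begin{lemma}\label{lem-pot}
Let $\alpha\leq1$. Then $G$ is nonincreasing, $H$ is nondecreasing, all potentials lie in $[H_1,G_1]$, and $\sum_kG_k-\sum_lH_l\geq\frac12(G_1-H_1)$.
\end{lemma}

\begin{proof}
The equation $Mf=\xi_{11}$ reads
\begin{equation}\label{pot}
G_k=\frac{\sum_lg_{kl}H_l+\ind_{\{k=1\}}}{\sum_lg_{kl}},\qquad
H_l=\frac{\sum_kg_{kl}G_k-\ind_{\{l=1\}}}{\sum_kg_{kl}} .
\end{equation}
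For $k<k'$, the ratio $g_{k'l}/g_{kl}$ is nonincreasing in $l$. So the probability vector proportional to $(g_{kl})_l$ decreases stochastically in $k$, and the same holds with rows and columns exchanged. The first formula in \eqref{pot} therefore sends a nondecreasing $H$ to a nonincreasing $G$, and the second sends a nonincreasing $G$ to a nondecreasing $H$. Since all weights are positive, their composition is a strict contraction for the seminorm $\max-\min$. Iterating from $H=0$ proves the monotonicity.

The weights $g_{kl}$ are nondecreasing in each index. Hence \eqref{pot} gives $G_k\geq\bar H$ and $H_l\leq\bar G$, where bars denote unweighted means. In particular, all potentials lie in $[H_1,G_1]$. Moreover, $N(\bar G-\bar H)$ is at least $G_1-\bar H$ and at least $\bar G-H_1$. Adding these bounds and using $\bar G\geq\bar H$ completes the proof.
\end{proof}

Write $w'\prec w$ if $s(w')=s(w)$ and, for each $k$, the sum of the $k$ largest coordinates of $r'$ is at most that of $r$, and likewise for $c'$ and $c$. Let $\MW_0\doteq\{w\in\HH:w\geq0\}$.

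\begin{prop}\label{prop-geom}
Let $0<\alpha\leq1$.
\begin{enumerate}
\item[1.] If $w\in\MW_\alpha^\circ$ and $w'\prec w$, then $w'\in\MW_\alpha^\circ$.
\item[2.] If $w\in\MW_\alpha^\circ$, $v\in\HH$ and $\|v-\one\|\leq1$, then $w+tv\in\MW_\alpha^\circ$ for all $t\geq0$.
\item[3.] If $\beta>\alpha$, then $\MW_\beta\subsetneq\MW_\alpha$.
\item[4.] Every compact subset of $\MW_0^\circ$ lies in $\MW_\alpha$ for all small $\alpha$.
\end{enumerate}
Parts 1 and 2 also hold for the closed cone $\MW_\alpha$.
\end{prop}

\begin{proof}
The interior of $\MW_\alpha$ is the set on which $\min_{kl}(a_k+b_l)>0$. For parts 1 and 2, it suffices to join $w$ to the target by a path along which this minimum does not decrease while it is positive. We may use \eqref{recip}, since any minimizing pair can be labeled $(1,1)$.

In part 1, up to permutations, $w'$ is obtained from $w$ by finitely many transfers from a larger coordinate to a smaller one that do not reverse their order. During such a transfer, \eqref{recip} is nonnegative by the monotonicity of $G$ and $H$.

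In part 2, Lemma \ref{lem-pot} shows that \eqref{recip} is at least $\frac12(G_1-H_1)$ in the direction $\one$. Subtracting $\frac12(G_1+H_1)$ from all potentials shows that it is at least $-\frac12(G_1-H_1)$ in the direction $v-\one$.

The statements for the closed cone follow by approximation. For part 1, approximate $w$ and $w'$ by $w+\ve\one$ and $w'+\ve\one$.

For part 3, suppose first that $\beta\leq1$. Fix $w$, and differentiate with respect to the exponent at a value $\alpha\leq1$ for which $q>0$. This gives
\[
\chi(a_k+b_l)+\dot q_{kl}/g_{kl}=\dot a_k+\dot b_l,\qquad M\dot q=0,
\]
where $\chi(t)\doteq\alpha^{-1}t\log t$ is convex. Multiply by $\tilde f_{kl}\doteq f_{kl}-\ind_{\{k=l=1\}}$ and sum. Since $M\tilde f=0$ and $\sum(G_k-H_l)\dot q_{kl}=0$, summation by parts yields
\[
\frac{\dot q_{11}}{g_{11}}=\sum_{k,l}\tilde f_{kl}\chi_{kl}
=\sum_{i,j\geq2}\Big(\sum_{k\geq i,\,l\geq j}f_{kl}\Big)
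(\chi_{ij}-\chi_{i-1,j}-\chi_{i,j-1}+\chi_{i-1,j-1}),
\]
where $\chi_{kl}\doteq\chi(a_k+b_l)$. The last factor is nonnegative by convexity. For $k\geq2$, the sequence $(f_{kl})_l$ has sum zero and can change sign only from positive to negative, so its tail sums are nonpositive. Hence $\dot q_{11}\leq0$. It follows that $\min q$ stays positive as the exponent decreases, and so $\MW_\beta\subset\MW_\alpha$.

If $\beta>1$, it remains to show that $\MW_\beta\subset\MW_1$. For $q\in\MI_\beta$, labeled as above, the concavity of $t^{1/\beta}$ gives $q_{11}+q_{kl}\leq q_{k1}+q_{1l}$. Summing over $k$ and $l$, we obtain
\[
\min q_1(Mq)=\frac{r_1+c_1}N-\frac s{N^2}\geq q_{11}\geq0 .
\]

To see that the inclusion is strict, define $q\in\MI_\alpha$ by $q_{11}=0$, $q_{k1}=q_{1l}=1$ and $q_{kl}=2^{1/\alpha}$ for $k,l\geq2$. By symmetry, the corresponding entries of $q_\beta(Mq)$ are $t$, $1-t/(N-1)$ and $2^{1/\alpha}+t/(N-1)^2$ for some $t$. Since $2^{\beta/\alpha}>2$, additivity forces $t<0$.

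For part 4, suppose all coordinates of $w$ are at least $N\ve$, and that $q=q_\alpha(w)$ has $q_{ij}<0$. Choose $k,l$ with $q_{il},q_{kj}\geq\ve$. Then $q_{kl}^\alpha=q_{kj}^\alpha+q_{il}^\alpha-q_{ij}^\alpha\geq2\ve^\alpha$. By Lemma \ref{lem-lift}, $2^{1/\alpha}\ve\leq\|w\|$, which fails for small $\alpha$.
\end{proof}

\begin{prop}\label{prop-adm}
The cone $\MW_\alpha$ is admissible for every $\alpha>0$.
\end{prop}

\begin{proof}
We must verify \eqref{fill}. Filling adds more to smaller coordinates and preserves their order, so $\Phi_t(w)-(t/N)\one\prec w$. For $\alpha\leq1$, the result now follows from parts 1 and 2 of Proposition \ref{prop-geom}.

Let $\alpha>1$ and $w\in\MW_\alpha^\circ$. The filling path is piecewise linear, with right derivative $\bar\xi_{I(w)J(w)}$ at $w$. The corresponding derivative $\dot q$ is a unit electrical current that enters uniformly on $I(w)$ and leaves uniformly on $J(w)$. By symmetry its potential is constant on each of these two sets. By the maximum principle, the difference $V$ of the two constants bounds all potential differences. Since $g_{11}$ is the largest conductance,
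\[
1=\sum_{k,l}\dot q_{kl}\leq N^2g_{11}V=N^2\dot q_{11}.
\]
Thus $\min q_\alpha(\Phi_t(w))\geq t/N^2$. This extends to $w\in\MW_\alpha$ by continuity, and Lemma \ref{lem-lift} gives \eqref{fill}.
\end{proof}

\section{Proof of Theorem \ref{th-uniq}}\label{sec-uniq}

We prove the following statement by induction on $k\geq2$:
\begin{enumerate}
\item[$(\mathrm U_k)$] For all admissible $D$, all $(\mu,\Sigma)$ and all $x$, the elements of $\MP(x)$ agree until the exit time from $D^{(k)}$.
\end{enumerate}
Section \ref{subs-harm} gives estimates that hold for every solution. Section \ref{subs-cone} uses $(\mathrm U_{k-1})$ to attach an exponent $\nu<1$ to a tangent cone. The probability of escaping from its edge decays with exponent $\nu$, whereas nonconstant harmonic functions grow strictly faster. Section \ref{subs-ind} turns this gap into $(\mathrm U_k)$.

We use some standard consequences of the submartingale formulation; see \cite[Chapters 6 and 12]{SV06}. A countable dense subset of $\MH$ determines $\MP(x)$. Hence the conditional law of the future of a solution after a stopping time is again a solution, and a solution can be continued after a stopping time by any measurable family of solutions. Since $\MP$ has compact values and a closed graph, optimizers can be selected measurably. Finally, uniqueness in a neighborhood of each point of an open set implies uniqueness until the exit time from that set.

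\subsection{Harmonic Functions}\label{subs-harm}

Write $D_\rho(x)\doteq D\cap B_\rho(x)$. In this subsection all radii satisfy $\rho|\mu|\leq1$. Since $s(Z(t))-s(Z(0))\geq s(X(t))$, the exit time from a ball of radius $C\rho$ has exponential tails on the time scale $\rho^2$, uniformly over solutions.

\begin{defn}\label{def-harm}
Let $O\subset D$ be relatively open and $h\geq0$. A locally bounded Borel function $u$ is harmonic in $O$ up to $h$ if, for each $x\in O$, there is an element of $\MP(x)$ under which
\[
\big|\E[u(Z(\tau))-u(Z(\sigma))]\big|\leq h\,\E[\tau-\sigma]
\]
for all stopping times $\sigma\leq\tau$ that are bounded by the exit time from a compact subset of $O$. When $h=0$, we call $u$ harmonic.
\end{defn}

\begin{lemma}\label{lem-harm}
There are constants $K,C<\infty$ and $c_0>0$ with the following properties, for all $x_0\in D$.
\begin{enumerate}
\item[1.] If $u$ is harmonic up to $h$ in a neighborhood of $\overline{D_{K\rho}(x_0)}$, then
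\[
\osc_{D_\rho(x_0)}u\leq(1-c_0)\osc_{D_{K\rho}(x_0)}u+Ch\rho^2 .
\]
\item[2.] If $\mu=0$ and $u\geq0$ is harmonic in $D_{3K\rho}(x_0)$, then $\sup u\leq C\inf u$ on $D_\rho(x_0)$.
\end{enumerate}
In addition, the following holds.
\begin{enumerate}
\item[3.] Let $O\subset D$ be connected and relatively open, and let $A$ be an open ball in $O\cap D^\circ$. The probability of hitting $A$ before leaving $O$ is bounded away from zero, over all solutions started in a given compact subset of $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_0\doteq8\rho/\kappa$, $y\doteq\Phi_{t_0}(x_0)$ and $K\doteq16/\kappa+9$, so that $B_{8\rho}(y)\subset D_{K\rho}(x_0)$. We first show that every solution started at $x\in D_\rho(x_0)$ satisfies
\begin{equation}\label{access}
\P\big(Z\text{ hits }B_{2\rho}(y)\text{ before leaving }B_{(K-1)\rho}(x_0)\big)\geq c_0 .
\end{equation}
Use Girsanov's theorem to add the drift $\bar\xi_{I(Z)J(Z)}/(\ve^2\rho)$ on the interval $[0,\ve^2\rho t_0]$. The integral of its square is at most $C/\ve^2$. Under the new measure, count this drift as part of the constraining term. The total constraining term then reaches size $t_0$ within the interval, and part 1 of Lemma \ref{lem-osc} applies with $\delta=0$. With probability at least $1/2$, the new driving process stays within $C\ve\rho$ of zero. For a small fixed $\ve$, the path then follows the curve $\{\Phi_t(x):t\leq t_0\}$ to within $\rho$. Changing the measure back proves \eqref{access}.

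In $D^\circ$, every solution is a Brownian motion. If $u\geq0$ is harmonic up to $h$, then on $B_{4\rho}(y)$ it differs by at most $Ch\rho^2$ from a nonnegative solution of $\ML v=0$. The classical Harnack inequality and \eqref{access} give
\begin{equation}\label{weakH}
\inf_{D_\rho(x_0)}u\geq c_0u(y)-Ch\rho^2 .
\end{equation}
Applying this to $u-\inf u$ and to $\sup u-u$, and adding, proves part 1.

For part 2, take $\rho=1$. By \eqref{weakH}, it suffices to bound $u$ on $D_1(x_0)$ when $u(y)\leq1$. Let $x\in D_2(x_0)$. By \eqref{fill}, a chain of interior balls along $t\mapsto\Phi_t(x)$ gives $u(\Phi_t(x))\leq C_1t^{-\theta}$ for $0<t\leq1$, with fixed $C_1$ and $\theta$.

Suppose $u(x)=\Lambda$ is large, and choose $t$ with $C_1t^{-\theta}=\Lambda/2$. The oscillation of $u$ on $D_{2t}(x)$ is at least $\Lambda/2$. A fixed number of applications of part 1 then produces $x'$ with $u(x')\geq2\Lambda$ and $|x'-x|\leq C\Lambda^{-1/\theta}$. If $\sup_{D_1(x_0)}u$ exceeded a large constant, repeating this step would give points in a compact subset of $D_2(x_0)$ along which $u\to\infty$. This contradicts local boundedness.

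For part 3, apply \eqref{access} with a small $\rho$ to reach a compact subset of $O\cap D^\circ$. The set $O\cap D^\circ$ is connected, because \eqref{fill} joins nearby interior points by two short filling curves and a segment. The support theorem for Brownian motion completes the proof.
\end{proof}

Iterating part 1 gives H\"older estimates up to the boundary, with some exponent $\eta_0>0$.

\subsection{Escape Probabilities and a Liouville Theorem}\label{subs-cone}

In this subsection we assume $(\mathrm U_{k-1})$, where $k\geq3$. Let $T=T'\times\R^m$ be admissible with $|I|+|J|=k$, let $\mu=0$, and put $\MN\doteq\{0\}\times\R^m$. Write $Z=(Z',Z'')$. Then $Z'$ is a weak solution in $T'$, and $Z''$ is a Brownian motion. Up to the hitting time $\tau_0$ of $\MN$, the process $Z$ is unique in law. Up to that time it is therefore strong Markov, and invariant under Brownian scaling and under translations along $\MN$.

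Let $S_R\doteq T'\cap\partial B_R(0)$, let $\tau_R$ be the hitting time of $S_R$ by $Z'$, and set
\[
h_R(x)\doteq\P_x(\tau_R<\tau_0),\qquad x\in T',\ 0<|x|\leq R.
\]
This function is positive and harmonic for $0<|x|<R$. Let $p\doteq\bar\xi_{IJ}/|\bar\xi_{IJ}|$. Fix a closed ball $A\subset T^\circ$ centered at $(p,0)$, of radius at most $1/4$, on which $s>0$.

Since $S_1$ is connected, Lemma \ref{lem-harm} and scaling give
\begin{equation}\label{sphere}
\sup_{S_\rho}u\leq C\inf_{S_\rho}u
\end{equation}
for every $u\geq0$ that is harmonic in $\{x\in T':0<|x|<2\rho\}$.

\begin{lemma}\label{lem-esc}
There is $\nu\in[0,1)$ such that $c_0R^{-\nu}\leq h_R\leq CR^{-\nu}$ on $S_1$ for all $R\geq2$. For each $\ve>0$, there is $R\geq2$ such that
\begin{equation}\label{hopf}
\inf_{z\in A}\P_z(Z\text{ hits }RA^\circ\text{ before }\MN)>R^{-\nu-\ve}.
\end{equation}
\end{lemma}

\begin{proof}
By the strong Markov property at $\tau_R$, \eqref{sphere} and scaling, $h_{RR'}(p)$ is comparable to $h_R(p)h_{R'}(p)$ for $R,R'\geq2$. Fekete's lemma gives the two-sided bound with some $\nu\in[0,\infty)$.

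To see that $\nu<1$, consider $g(x)\doteq(s(x)+|x|/2)^+$ on $\HH_{IJ}$. This function is convex and is nondecreasing in each direction $\xi_{ij}$. Let $A'$ be the projection of $A$ onto $\HH_{IJ}$. Since $\dim\HH_{IJ}\geq2$, we have $\ML g\geq c_0/\rho$ on $\rho A'$.

For $\rho=2^j\in[2,R/2]$, these balls are disjoint. By part 3 of Lemma \ref{lem-harm} and scaling, the process $Z'$ started at $p$ spends expected time at least $c_0\rho^2h_\rho(p)$ in $\rho A'$ before $\tau_0\wedge\tau_R$. It\^o's formula, applied to mollifications of $g$, gives
\[
CR^{1-\nu}\geq\E_pg(Z'(\tau_0\wedge\tau_R))\geq c_0\sum_{2\leq2^j\leq R/2}2^{j(1-\nu)} .
\]
Letting $R\to\infty$ shows that $\nu<1$.

For \eqref{hopf}, fix $\theta>0$ and let $R_1$ be large. From $z\in A$, the event $\{\tau_{R_1}<\tau_0\}$ has probability at least $c_0R_1^{-\nu}$. Outside an event of probability at most $C\exp(-c_0R_1^\theta)$, we have $\tau_{R_1}\leq R_1^{2+\theta}$ and $|Z''(\tau_{R_1})|\leq R_1^{1+\theta}$.

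Let $j\doteq\lceil\theta\log_2R_1\rceil$ and $R\doteq2^jR_1$. After $\tau_{R_1}$, ask the process to avoid $\MN$ while it visits the balls $(0,Z''(\tau_{R_1}))+2^iR_1A$ for $i=1,\dots,j$ in turn, and then $RA^\circ$. By invariance and part 3 of Lemma \ref{lem-harm}, each step has conditional probability at least $c_0$. So the infimum in \eqref{hopf} is at least $c_0R_1^{-\nu-C\theta}$, with $C$ independent of $\theta$. Take $\theta$ small and then $R_1$ large.
\end{proof}

\begin{lemma}[{\bf Liouville Theorem}]\label{lem-liou}
Suppose that $m=0$, or that solutions in $T$ are unique in law. Then there is $\beta\in(\nu,1)$ such that every harmonic function $u$ on $T$ with $|u(z)|\leq C(1+|z|)^\beta$ is constant.
\end{lemma}

\begin{proof}
First let $m=0$, and assume $u(0)=0$. By Lemma \ref{lem-harm}, $u$ is continuous. Since $u(0)$ is an average of values of $u$ on $S_\rho$, each of $u$ and $-u$ is nonnegative somewhere on $S_\rho$.

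For $\rho\leq R$, let $\Lambda_\rho\doteq\sup_{S_\rho}|u|/h_R$. If $2\rho\leq R$, stopping at $\tau_0\wedge\tau_{2\rho}$ shows that the two functions $\Lambda_{2\rho}h_R\pm u$ are nonnegative for $0<|x|<2\rho$. They are harmonic there, by uniqueness up to $\tau_0$. Each is at least $\Lambda_{2\rho}h_R$ at some point of $S_\rho$. By \eqref{sphere}, applied to these functions and to $h_R$, each is at least $c_0\Lambda_{2\rho}h_R$ on all of $S_\rho$. Thus $\Lambda_\rho\leq(1-c_0)\Lambda_{2\rho}$.

Iterating, we find $\eta>0$ such that
\[
\sup_{S_\rho}|u|\leq C2^{-j(\nu+\eta)}\sup_{S_{2^j\rho}}|u|,\qquad\rho>0,\ j\geq1 .
\]
Hence any $\beta\in(\nu,1\wedge(\nu+\eta))$ has the required property.

Now let $m>0$, with the same $\beta$. By uniqueness, $u(\cdot+y)-u$ is harmonic for each $y\in\MN$. The H\"older estimate on large balls shows that taking such a difference lowers the growth exponent by $\eta_0$, and that the difference vanishes once the exponent becomes negative. So all differences of sufficiently high order vanish, and $u(x,\cdot)$ is a polynomial for each $x\in T'$. It is constant because $\beta<1$. Thus $u$ is a harmonic function on $T'$, and the first case applies.
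\end{proof}

\subsection{The Induction}\label{subs-ind}

\begin{proof}[Proof of Theorem \ref{th-uniq}]
Existence was shown in Remark \ref{rem-compact}.

Near a point of depth $2$, only one direction $\xi_{ij}$ is used, and $\Phi_t(x)=x+t\xi_{ij}$ for small $t$. Two solutions with the same driving path and starting point differ there by $(Y^1_{ij}-Y^2_{ij})\xi_{ij}$. While $Y_{ij}^1>Y_{ij}^2$, the first solution lies in $D^\circ$ by \eqref{fill}, so $Y_{ij}^1$ cannot increase. By symmetry the two solutions coincide. This proves $(\mathrm U_2)$.

Let $k\geq3$ and assume $(\mathrm U_{k-1})$. In Steps 1--3 we prove the assertion of $(\mathrm U_k)$ for any domain $D$ that satisfies the following condition:
\begin{equation}\label{extra}
\text{Lemma \ref{lem-liou} applies to the tangent cone at each point of depth $k$.}
\end{equation}
Step 4 removes this condition.

\smallskip\noindent\emph{Step 1. Extremal solutions.}
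Let $O\doteq D^{(k)}$ and $V\doteq\dist(\cdot,D\setminus O)^{-4}$, with $V\doteq0$ if $O=D$. For $\theta>0$ and $0\leq f\in\mathcal C_c(O)$, set
\[
\mathcal J\doteq\int_0^\infty e(t)f(Z(t))\,dt,\qquad e(t)\doteq\exp\Big(-\int_0^t(\theta+V(Z(t')))\,dt'\Big).
\]
By Lemma \ref{lem-osc}, solutions are locally $\frac13$-H\"older. So $e$ vanishes after the exit time from $O$, and by Fatou's lemma $\mathcal J$ is continuous at almost every path of every solution.

Let $\bar u(x)$ and $\underline u(x)$ be the maximum and the minimum of $\E\mathcal J$ over $\MP(x)$. By Remark \ref{rem-compact}, $\bar u$ is upper and $\underline u$ is lower semicontinuous. Both vanish outside $O$ and, by Lemma \ref{lem-osc}, at infinity. Under an optimal law, the conditional law of the future is again optimal, since otherwise concatenation would improve it. Hence, for $u=\bar u$ or $\underline u$, the corresponding optimal law satisfies
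\begin{equation}\label{dpp}
\E[\mathcal J\mid\mathcal F_\tau]=\int_0^\tau e(t)f(Z(t))\,dt+e(\tau)u(Z(\tau))
\end{equation}
for all finite stopping times $\tau$. In particular, both functions are harmonic up to a finite constant in each relatively compact open subset of $O$.

Suppose that $\Lambda\doteq\max(\bar u-\underline u)$ is positive, and let it be attained at $x_0$. The two optimal laws from a given point agree until the exit time from $D^{(k-1)}$. For stopping times $\tau$ bounded by that exit time, \eqref{dpp} gives
\[
(\bar u-\underline u)(x)=\E_x[e(\tau)(\bar u-\underline u)(Z(\tau))].
\]
The lower semicontinuous function $v\doteq\Lambda-(\bar u-\underline u)\geq0$ is therefore strictly positive on $D^{(k-1)}$, and it satisfies
\begin{equation}\label{super}
v(x)\geq\E_xv(Z(\tau)).
\end{equation}
It follows that $x_0$ has depth $k$. Let $T=T'\times\MN$ be its tangent cone, and let $\nu<\beta<1$ be the exponents of Section \ref{subs-cone}.

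Rescale space about $x_0$ by $\rho^{-1}$ and time by $\rho^{-2}$. By Lemmas \ref{lem-tan} and \ref{lem-osc}, rescaled solutions with bounded starting points are tight as $\rho\to0$. Their limits are weak solutions in $T$ with zero drift. Moreover, the rescaled sets $D\setminus D^{(k-1)}$ accumulate only at points of depth $k$ in $T$, that is, on $\MN$.

\smallskip\noindent\emph{Step 2. A lower bound for $v$.}
Choose $\ve\in(0,\beta-\nu)$, and take $R$ from \eqref{hopf}. The event in \eqref{hopf} is open in path space, and a path in it stays a positive distance from $\MN$ until it enters $RA^\circ$. By the convergence just described, for all small $\rho$, every solution started in $x_0+\rho A$ hits $x_0+R\rho A$ before leaving $D^{(k-1)}$ with probability at least $R^{-\nu-\ve}$. By \eqref{super},
\[
\inf_{x_0+\rho A}v\geq R^{-\nu-\ve}\inf_{x_0+R\rho A}v>0 .
\]
Since $v(x_0)=0$, iteration gives a sequence $\rho\to0$ along which
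\begin{equation}\label{lower}
\osc_{D_\rho(x_0)}v\geq c_0\rho^{\nu+\ve}.
\end{equation}

\smallskip\noindent\emph{Step 3. An upper bound.}
We claim that $\osc_{D_\rho(x_0)}u\leq C\rho^\beta$ for $u=\bar u$ and for $u=\underline u$. If not, then
\[
\Theta(\rho)\doteq\sup_{\rho'\geq\rho}\ (\rho')^{-\beta}\osc_{D_{\rho'}(x_0)}u
\]
tends to infinity as $\rho\to0$. There are then $\rho_n\to0$ with $\osc_{D_{\rho_n}(x_0)}u\geq\frac12\rho_n^\beta\Theta(\rho_n)$. Define
\[
u_n(z)\doteq\frac{u(x_0+\rho_nz)-u(x_0)}{\rho_n^\beta\,\Theta(\rho_n)} .
\]
These functions have oscillation at least $1/2$ on the unit ball, and at most $R^\beta$ on each ball $B_R(0)$ with $R\geq1$. They are harmonic for the rescaled problems up to constants that tend to zero.

By the H\"older estimate, a subsequence converges locally uniformly to a nonconstant continuous function on $T$ with growth exponent $\beta$. Take weak limits of the solutions provided by Definition \ref{def-harm}, stopped at radii whose exit times are almost surely continuous. This shows that the limit function is harmonic on $T$, which contradicts Lemma \ref{lem-liou}. The claim follows.

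The claim contradicts \eqref{lower}, because $\beta>\nu+\ve$. Thus $\bar u=\underline u$ for all $f$ and $\theta$. By uniqueness of Laplace transforms, the one-dimensional distributions of $Z$ killed at rate $V$ are the same for all solutions. By conditioning, so are its finite-dimensional distributions. The survival weight is positive before the exit time from $O$, so the law of $Z$ up to that time is unique.

\smallskip\noindent\emph{Step 4. Removal of \eqref{extra}.}
Let $T'\subset\HH_{IJ}$ be admissible with $|I|+|J|=k$. Its only point of depth $k$ is the vertex, where the tangent cone is $T'$ itself and $m=0$. So \eqref{extra} holds for $T'$, and solutions in $T'$ are unique in law.

We deduce uniqueness in $T'\times\R^m$. Write the driving process as $(X',\ell(X')+X'')$, where $\ell$ is linear and $X'$ and $X''$ are independent Brownian motions. Then $X'$ remains a Brownian motion when the whole path of $X''$ is added to the initial $\sigma$-field. By uniqueness in $T'$, the process $Z'$ is independent of $X''$.

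It remains to see that $X'$ is a fixed function of $Z'$. By It\^o's formula and Lemma \ref{lem-osc}, the discounted occupation measure $\pi$ of $Z'$ satisfies $(1-\ML^*)\pi=\delta_{Z'(0)}-\operatorname{div}\varpi$ for a finite vector measure $\varpi$. The resolvent kernel and its gradient are integrable, so $\pi$ has a density. The set $\partial T'$ is Lebesgue null, because \eqref{fill} excludes points of density. Hence $X'=\int\ind_{\{Z'\notin\partial T'\}}\,dZ'$.

Uniqueness thus holds in $T'\times\R^m$. So \eqref{extra} holds for every admissible domain, and $(\mathrm U_k)$ follows. Taking $k=|I|+|J|$ proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{th-limit}}\label{sec-limit}

We use a deterministic form of the state space collapse of \cite{SW12}. A proof is included in Appendix \ref{ap-ssc}.

\begin{lemma}[{\bf State Space Collapse}]\label{lem-ssc}
For each $\delta>0$, there exist $T,m_0<\infty$ and $\eta\in(0,1/2)$ with the following property under MW-$\alpha$. Suppose that $m\geq m_0$, $\|Q(0)\|\leq m$, $t\leq2Tm$, and
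\begin{equation}\label{regular}
\max_{t'\leq t}\Big\|\sum_{u=1}^{t'}(A(u)-\lambda)\Big\|\leq\eta m .
\end{equation}
If $t\geq Tm$, or if $\dist(Q(0),\MI_\alpha)\leq\eta m$, then $\dist(Q(t),\MI_\alpha)\leq\delta m$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th-limit}]
Since $MS=\one$ for every permutation matrix, \eqref{dyn} gives
\[
M\hat Q^n=M\hat Q^n(0)+X^n+\sum\xi_{ij}Y^n_{ij},
\]
where $X^n$ and $Y^n$ are the interpolated and rescaled partial sums of $MA^n-\one$ and $U^n$. By Donsker's theorem, $X^n$ converges to a $(\mu,\Sigma)$ Brownian motion.

Fix a horizon $t_0$ and a level $R$, and stop the process when $\|\hat Q^n\|$ reaches $R$. Apply Lemma \ref{lem-ssc} with $m=(R+1)n$. The centered and rescaled arrival processes are tight with continuous limits, and $\lambda^n\to\lambda$. So, with probability tending to one, \eqref{regular} holds on every interval of length at most $2Tm$ in $[0,n^2t_0]$. As $\delta$ is arbitrary, $\dist(\hat Q^n,\MI_\alpha)\to0$ in probability, uniformly up to $t_0$ and the stopping time.

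By compactness, if $q$ is bounded, is close to $\MI_\alpha$ and has $q_{ij}=0$, then $Mq$ is close to $F_{ij}$. Part 2 of Lemma \ref{lem-osc} therefore applies to the stopped workload, with $\delta\to0$ in probability. Its constant does not depend on $R$. So the probability of stopping before $t_0$ tends to zero as $n\to\infty$ and then $R\to\infty$.

By Remark \ref{rem-compact}, the sequence $M\hat Q^n$ is tight and its limits are weak solutions. Proposition \ref{prop-adm} and Theorem \ref{th-uniq} identify the limit. Finally, $\hat Q^n-q_\alpha(M\hat Q^n)\to0$, because $q\mapsto q_\alpha(Mq)$ is Lipschitz and fixes every point of $\MI_\alpha$.
\end{proof}

\section{Proof of Theorem \ref{th-opt}}\label{sec-opt}

Both assumptions are in force in this section, so $\mu=-\one$. Section \ref{subs-ineq} derives inequalities that hold under every policy. Section \ref{subs-least} shows that a complementarity condition singles out their least solution. Section \ref{subs-stat} passes to the stationary regime, and Section \ref{subs-end} completes the proof.

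\subsection{Inequalities Valid for All Policies}\label{subs-ineq}

For $w\in\HH$, define the vector of partial sums $\Pi w\in\R^{2N-1}$ by
\[
(\Pi w)_k\doteq r_1+\dots+r_k,\qquad(\Pi w)_{2N-k}\doteq c_1+\dots+c_k,\qquad1\leq k\leq N .
\]
Let $w^\downarrow$ be obtained by sorting $r$ and $c$ in decreasing order. Set
\[
\zeta(w)\doteq\Pi w^\downarrow,\qquad\MZ_\alpha\doteq\zeta(\MW_\alpha),\qquad e\doteq\Pi\one .
\]
Thus $\zeta_N(MQ)=\|Q\|$. Inequalities between vectors are coordinatewise, and for $z\in\R^{2N-1}$ we put $z_0\doteq z_{2N}\doteq0$.

Consider any policy. Let $\tilde A(t+1)$ be obtained from $A(t+1)$ by the row and column permutations that sort $MQ(t)$. By symmetry, the $\tilde A(t)$ are i.i.d.\ with the law of $A(1)$, whatever the policy. Each $\zeta_k$ is a maximum of sums over subsets of ports. Evaluating at time $t+1$ the sum that is maximal at time $t$ gives
\begin{equation}\label{onesided}
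\zeta(MQ(t+1))-\zeta(MQ(t))\geq\Pi\big(M\tilde A(t+1)-\one\big).
\end{equation}
The rescaled partial sums of the right side converge in law to $\chi\doteq\Pi X$, where $X$ is a $(-\one,\Sigma)$ Brownian motion. We extend $\chi$ to negative times with stationary independent increments.

\begin{defn}[{\bf Feasible Path}]
Let $\alpha\in[0,1]$, and let $x$ be a continuous $\R^{2N-1}$-valued path on $[0,T]$. A continuous path $z$ is $\alpha$-feasible for $x$ if it takes values in $\MZ_\alpha$ and $z-x$ is nondecreasing. Let $\Gamma_\alpha^T(x)$ be the coordinatewise infimum of $z(T)$ over all such paths.
\end{defn}

Fix $\hat v\in\HH$ with $\|\hat v-\one\|<1$ whose row and column parts are strictly decreasing, and put $v\doteq\Pi\hat v$. By part 2 of Proposition \ref{prop-geom}, which is obvious for $\alpha=0$, the set $\MZ_\alpha$ is preserved by adding any positive multiple of a vector near $v$. So if $z$ is feasible for $x$, then $z+(x'-x)+Cv\sup|x'-x|$ is feasible for $x'$. Hence $\Gamma_\alpha^T$ is finite and Lipschitz in the uniform norm. It is also nonnegative and positively homogeneous.

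By part 3 of Proposition \ref{prop-geom}, $\Gamma^T_\alpha$ is nondecreasing in $\alpha$. If $z$ is $0$-feasible and $\ve>0$, then part 4 shows that $z+\ve e$ is $\alpha$-feasible for small $\alpha$. Thus
\begin{equation}\label{alpha0}
\Gamma^T_\alpha(x)\downarrow\Gamma^T_0(x)\qquad\text{as }\alpha\downarrow0 .
\end{equation}
A feasible path remains feasible on a subinterval. Therefore $\Gamma^T_\alpha(\chi(\cdot-T))$ is nondecreasing in $T$, and we can define
\begin{equation}\label{def-gamma}
\bar z^\alpha\doteq\lim_{T\to\infty}\Gamma^T_\alpha(\chi(\cdot-T)),\qquad
\gamma(\alpha)\doteq\E\bar z^\alpha_N=\lim_{T\to\infty}\E\Gamma_\alpha^T(\chi)_N .
\end{equation}

\subsection{A Comparison Lemma}\label{subs-least}

\begin{lemma}\label{lem-least}
Let $0<\alpha\leq1$, and let $z=\zeta(w)$ be $\alpha$-feasible for $x$, with $w$ continuous. Suppose that $z_N-x_N$ increases only when $w\in\partial\MW_\alpha$. For $k\neq N$, suppose that $z_k-x_k$ increases only when $2z_k=z_{k-1}+z_{k+1}$. Then $z\leq z'$ for every $z'$ that is $\alpha$-feasible for $x$ and has $z'(0)\geq z(0)$.
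\end{lemma}

\begin{proof}
Let $z''\doteq z'+\ve v$ with $\ve>0$. Then $z''=\zeta(w'')$ with $w''\in\MW_\alpha^\circ$, and $2z''_k>z''_{k-1}+z''_{k+1}$ for $k\neq N$. Suppose there is a first time $t>0$ at which $z_k=z_k''$ for some $k$.

If $k\neq N$, then $2z_k>z_{k-1}+z_{k+1}$ at time $t$. If $k=N$, then $w(t)\prec w''(t)$, so $w(t)\in\MW_\alpha^\circ$ by Proposition \ref{prop-geom}. In both cases $z_k-x_k$ is constant near $t$. So $z_k''-z_k$ is nondecreasing near $t$, although it is positive before $t$ and zero at $t$. This is a contradiction. Thus $z\leq z''$, and we let $\ve\downarrow0$.
\end{proof}

\subsection{Stationary Limits}\label{subs-stat}

\begin{lemma}\label{lem-stat}
Let $\alpha>0$. Then $\E\|\bar Q^{n,\alpha}\|^2\leq Cn^2$ for large $n$, and every limit in law of $\bar Q^{n,\alpha}/n$ takes values in $\MI_\alpha$.
\end{lemma}

\begin{proof}
Let $Q$ be the two-sided stationary chain. Fix $\delta>0$, and call $q$ \emph{bad} if $\dist(q,\MI_\alpha)>2\delta\|q\|$. Suppose that $\|Q(0)\|=k$, and that \eqref{regular} holds with $m=2k\geq m_0$ on the interval $[-\lceil Tm\rceil,0]$. At most $N=\|\lambda\|$ packets leave in each slot, so $\|Q(-\lceil Tm\rceil)\|\leq k+\eta m\leq m$. By Lemma \ref{lem-ssc}, $Q(0)$ is not bad. Hoeffding's inequality now gives, for all large $n$,
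\begin{equation}\label{bad}
\P\big(\|Q(0)\|=k,\ Q(0)\text{ is bad}\big)\leq Ce^{-c_0k},\qquad k\geq0,
\end{equation}
with constants that depend on $\delta$ but not on $n$. This proves the second assertion.

If $q\in\MI_\alpha\setminus\{0\}$ and $q_{ij}=0$, then $r_i+c_j<2s/N$. Indeed, $r_i$ and $c_j$ are minimal, and equality would force all entries of $q$ to be equal. By compactness, we can choose $\theta\in(0,2)$ and $\delta>0$ so that $r_i+c_j\leq\theta s/N$ whenever $q_{ij}=0$ and $q$ is not bad.

The quadratic form $V(w)\doteq|w|^2-\theta s(w)^2/N$ is positive definite, and
\[
\lan\xi_{ij},\nabla V\ran=2(r_i+c_j-\theta s/N),\qquad\lan\one,\nabla V\ran=2(2-\theta)s .
\]
With $F(q)\doteq V(Mq)^{3/2}$, Taylor's formula gives
\begin{align*}
\E[F(Q(1))\mid Q(0)=q]-F(q)
&\leq-\frac{2c_0}n\|q\|^2+C(1+\|q\|)+C\|q\|^2\ind_{\{q\text{ is bad}\}}\\
&\leq-\frac{c_0}n\|q\|^2+Cn+C\|q\|^2\ind_{\{q\text{ is bad}\}} .
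\end{align*}
If a transition kernel $P$ satisfies $PF\leq F-f_1+f_2$ with $F,f_1,f_2\geq0$, then $\pi f_1\leq\pi f_2$ for each stationary distribution $\pi$ \cite{GZ08}. Together with \eqref{bad}, this proves the first assertion.
\end{proof}

Run each switch in stationarity under MW-$\alpha$. By Lemma \ref{lem-stat} and Theorem \ref{th-limit}, every subsequence has a further subsequence along which $M\hat Q^n$ converges to a stationary weak solution $W$. We may take the convergence jointly with that of the walk in \eqref{onesided} to $\chi$. Let $z^*\doteq\zeta(W)$. By uniform integrability, along this subsequence,
\begin{equation}\label{mean}
n^{-1}\E\|\bar Q^{n,\alpha}\|\to\E z_N^*(0)<\infty .
\end{equation}
By \eqref{onesided} and Proposition \ref{prop-geom}, $z^*$ is $(\alpha\wedge1)$-feasible for $\chi$. Hence $z^*(0)$ stochastically dominates $\bar z^{\alpha\wedge1}$.

\begin{lemma}\label{lem-ident}
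If $0<\alpha\leq1$, then $z^*(0)$ has the law of $\bar z^\alpha$. Moreover, for $\delta\in(0,1)$ and $T>0$,
\begin{equation}\label{mix}
\gamma(\alpha)\leq(1-\delta)^{-1}\E\Gamma_\alpha^T(\chi)_N+N\,\E(\bar z^1_N-\delta T)^+ .
\end{equation}
\end{lemma}

\begin{proof}
We first check that $z^*$ satisfies the hypotheses of Lemma \ref{lem-least}. By Skorokhod's representation, we may assume that $\hat Q^n\to q_\alpha(W)$ locally uniformly.

On a compact time interval where $W\in\MW_\alpha^\circ$, no queue is empty for large $n$. So the $N$th coordinate of \eqref{onesided} is an equality there. Next let $k<N$, and consider a compact interval where $2z^*_k>z^*_{k-1}+z^*_{k+1}$. There the $k$ largest rows of $W$ are strictly larger than the other rows. For large $n$, the set of the $k$ largest rows of $MQ^n$ does not change, and by Lemma \ref{lem-lift} none of these rows contains an empty queue. So the $k$th coordinate of \eqref{onesided} is an equality. Columns are treated in the same way.

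Now let $\chi^\delta(t)\doteq\chi(t)+\delta te$, and let $z$ be $\alpha$-feasible for $\chi^\delta$. Define
\[
z'(t)\doteq z(t)+(z_N^*(0)-\delta t)^+e .
\]
This path lies in $\MZ_\alpha$ and has $z'(0)\geq z^*(0)$. It is feasible for $\chi$, because
\[
z'(t)-\chi(t)=z(t)-\chi^\delta(t)+(z^*_N(0)\vee\delta t)\,e .
\]
Apply Lemma \ref{lem-least} and take the infimum over $z$. This gives
\[
z^*(T)\leq\Gamma_\alpha^T(\chi^\delta)+(z_N^*(0)-\delta T)^+e .
\]

Since $\chi$ has drift $-e$, the process $\chi^\delta$ has the law of $(1-\delta)^{-1}\chi((1-\delta)^2\,\cdot)$. By stationarity, homogeneity and monotonicity in $T$,
\begin{equation}\label{slack}
\E z^*(0)\leq(1-\delta)^{-1}\E\Gamma_\alpha^T(\chi)+\E(z_N^*(0)-\delta T)^+\,e .
\end{equation}
Letting $T\to\infty$ and then $\delta\to0$ gives $\E z^*(0)\leq\E\bar z^\alpha$. Stochastically ordered random vectors with the same finite mean have the same law, which proves the first assertion. Inequality \eqref{mix} follows from \eqref{slack} and $\bar z^\alpha\leq\bar z^1$.
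\end{proof}

\subsection{Completion of the Proof}\label{subs-end}

\begin{proof}[Proof of Theorem \ref{th-opt}]
Part 1 follows from \eqref{mean}, the domination stated after it, and Lemma \ref{lem-ident}. In particular, $\gamma(1)<\infty$.

For part 3, fix an integer $T$ and let $t\geq n^2T$. The set $\MZ_0$ is convex. So by \eqref{onesided}, the rescaled linear interpolation of $\zeta(MQ^n)$ on $[t-n^2T,t]$ is $0$-feasible for a rescaled random walk $\chi^n$. The law of $\chi^n$ depends neither on $t$ nor on the policy. Therefore
\[
n^{-1}\E\|Q^n(t)\|\geq\E\Gamma_0^T(\chi^n)_N .
\]
Let $t\to\infty$. Then let $n\to\infty$, using the continuity of $\Gamma_0^T$ and Fatou's lemma. Finally let $T\to\infty$.

We turn to part 2. The function $\gamma$ is nondecreasing by \eqref{def-gamma}. In \eqref{mix}, let $\alpha\downarrow0$ and use \eqref{alpha0}. Then let $T\to\infty$ and $\delta\to0$. This shows that $\gamma(\alpha)\to\gamma(0)$.

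Finally, suppose that $\gamma(\alpha)=\gamma(\beta)$ for some $0<\alpha<\beta\leq1$. Then almost surely $\bar z^\alpha\leq\bar z^\beta$, with equal $N$th coordinates. By Lemma \ref{lem-ident} and part 1 of Proposition \ref{prop-geom}, $\bar z^\alpha\in\MZ_\beta$ almost surely. So the stationary solution $W$ for the exponent $\alpha$ stays in $\MW_\beta$.

However, $\MW_\alpha\setminus\MW_\beta$ is nonempty and relatively open, so it contains a ball. By part 3 of Lemma \ref{lem-harm}, $W$ enters this ball with positive probability. This contradiction shows that $\gamma$ is strictly increasing on $(0,1]$, and hence on $[0,1]$.
\end{proof}

\appendix

\section{Proof of the Tangent Cone Lemma}\label{ap-tan}

The factor $\R^m$ can be absorbed into $\MN$, so we assume $m=0$. If $(I_0,J_0)=(I,J)$, then $x_0=0$ and $T=D$. We exclude this case from now on.

For bounded $w$ and $t$ and for small $\rho$, the map $\Phi_{\rho t}$ acts on $x_0+\rho w$ only through the ports in $I_0$ and $J_0$. So \eqref{fill} passes to any limit of $(D-x_0)/\rho$, with filling restricted to these ports. It remains to identify the limit. When $D=\MW_\alpha^{IJ}$, we write $q^0\doteq q_\alpha(x_0)$. Its zero entries form the block $I_0\times J_0$.

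\smallskip\noindent\emph{Case 1: $D=\MW_\alpha^{IJ}$ with $\alpha>1$.}
Let $\mathcal A$ be the space of additive matrices that vanish on the block. Put $g_{kl}\doteq\alpha^{-1}(q^0_{kl})^{1-\alpha}$ off the block and $g_{kl}\doteq0$ on it. Define
\[
\MN\doteq\{M(g_{kl}u_{kl}):u\in\mathcal A\}.
\]
An additive matrix $u$ defines the linear functional $Mq\mapsto\lan u,q\ran$ on $\HH_{IJ}$. For $u\in\mathcal A\setminus\{0\}$, this functional vanishes on $\HH_{I_0J_0}$ and is positive at $M(g_{kl}u_{kl})$. Counting dimensions gives $\HH_{IJ}=\HH_{I_0J_0}\oplus\MN$. The rows of $(g_{kl}u_{kl})$ indexed by $I_0$ are equal, and so are the columns indexed by $J_0$. Thus $\MN$ has the required form. Let $P$ be the projection onto $\HH_{I_0J_0}$ along $\MN$.

Let $w_\rho\to w$. By Lemma \ref{lem-lift}, the matrices $(q_\alpha(x_0+\rho w_\rho)-q^0)/\rho$ are bounded. Let $\dot q$ be a limit point, so that $M\dot q=w$. Differentiating the $\alpha$th powers shows that $(\alpha(q^0_{kl})^{\alpha-1}\dot q_{kl})\in\mathcal A$. Hence the part of $\dot q$ off the block has its workload in $\MN$. On the block, $\dot q^\alpha$ is additive by homogeneity. So the block of $\dot q$ equals $q_\alpha(Pw)$. It follows that
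\[
\rho^{-1}\min q_\alpha(x_0+\rho w)\to\min q_\alpha(Pw)
\]
locally uniformly. The lemma holds with $T'=\MW_\alpha^{I_0J_0}$.

\smallskip\noindent\emph{Case 2: all other domains.}
We claim that the limit is $T=\{\psi\geq0\}$, where
\begin{equation}\label{psi}
\psi=\beta_1\min_{I_0}r+\beta_2\min_{J_0}c+\ell
\end{equation}
is positive somewhere, $\beta_1,\beta_2\geq0$, and $\ell$ is linear. This is immediate for the second type of domain in Definition \ref{def-adm}, which includes $\MW_1^{IJ}$. So let $D=\MW^{IJ}_\alpha$ with $\alpha<1$.

Suppose first that $I_0\neq I$ and $J_0\neq J$. The map $u\mapsto Mu^{1/\alpha}$ on additive matrices is $\mathcal C^1$. Its derivative at $(q^0)^\alpha$ is invertible, because the edges with positive conductance connect all ports. So the limit is given by $\psi(w)=\min_{I_0\times J_0}(\dot a_i+\dot b_j)$, where $(\dot a_i+\dot b_j)$ is the image of $w$ under the inverse derivative. The rows in $I_0$ have equal conductances. Hence $\dot a_i-\dot a_{i'}=\beta_1(r_i-r_{i'})$ for $i,i'\in I_0$, with $\beta_1>0$, and similarly for columns. This gives \eqref{psi}.

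Suppose next that $J_0=J$; the case $I_0=I$ is symmetric. We show that $\psi=\min_{I_0}r$ works. The rows of $x_0$ in $I_0$ vanish, so $x_0+\rho w\notin D$ when $\psi(w)<0$. For the other direction, write $q_\alpha(x_0+\rho w)^\alpha=(a_k+b_l)$. Any row of $q^0$ outside $I_0$ is constant and positive, so Lemma \ref{lem-lift} gives $b_l-b_{l'}=O(\rho)$. If $a_i+b_j\leq0$ for some $i\in I_0$, then every entry of row $i$ is at most $C\rho^{1/\alpha}=o(\rho)$. For small $\rho$ this is impossible when $\psi(w)$ is bounded below by a positive constant. The claim is proved.

Finally, consider the subspace on which $r$ is constant over $I_0$ and $c$ is constant over $J_0$. Together with $\HH_{I_0J_0}$ it spans $\HH_{IJ}$, and the two subspaces meet in the line through $\bar\xi_{I_0J_0}$. On this subspace $\psi$ is linear, and $\psi(\bar\xi_{I_0J_0})>0$ by \eqref{fill}. Let $\MN$ be the kernel of $\psi$ there. Then $\MN$ is a complement of $\HH_{I_0J_0}$, and $\psi$ is invariant under translation by $\MN$. The lemma holds with $T'=T\cap\HH_{I_0J_0}$. \qed

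\section{Proof of the State Space Collapse Lemma}\label{ap-ssc}

For $q\geq0$, define $F(q)\doteq\sum q_{ij}^{1+\alpha}/(1+\alpha)$ and
\begin{align*}
\mathcal D(q)&\doteq\max_S\lan q^\alpha,S\ran-\lan q^\alpha,\lambda\ran,\\
\mathcal E(q)&\doteq F(q)-\min\{F(q'):q'\geq0,\ Mq'\geq Mq\}.
\end{align*}
Both $\mathcal D$ and $\mathcal E$ are nonnegative and continuous, the minimum being a finite convex function of $Mq$.

Both vanish exactly on $\MI_\alpha$. For $\mathcal D$, note that $\lambda$ is a convex combination of all permutation matrices with positive weights. So $\mathcal D(q)=0$ if and only if all permutations have the same weight, that is, $q^\alpha$ is additive. For $\mathcal E$, the Kuhn--Tucker conditions show that $\mathcal E(q)=0$ if and only if $q^\alpha=(a_i+b_j)$ with $a,b\geq0$. Every nonnegative additive matrix has such a representation.

Consider a sequence of paths with $m\to\infty$ and $\|Q(0)\|\leq m$ that satisfy \eqref{regular} with $\eta\to0$. Along a subsequence, $Q(m\,\cdot)/m$ converges uniformly to a Lipschitz path $q$ with $\dot q=\lambda-\bar S+\bar U$ almost everywhere. Here $\bar S(t)$ is a convex combination of maximizers of $\lan q(t)^\alpha,\cdot\ran$. The term $\bar U$ is nonnegative, and $\bar U_{ij}=0$ when $q_{ij}>0$. Therefore
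\[
\frac d{dt}F(q)=-\mathcal D(q),\qquad\frac d{dt}Mq\geq0 .
\]
So all such limit paths stay in one compact set, and $\mathcal E$ is nonincreasing along them.

Choose $\ve>0$ so that, on this compact set, $\mathcal E\leq\ve$ implies $\dist(\cdot,\MI_\alpha)\leq\delta/2$. On the part of the set where $\mathcal E\geq\ve$, the function $\mathcal D$ is bounded away from zero. Hence there is $T\geq1$, the same for all limit paths, such that $\mathcal E(q(t))\leq\ve$ for $t\geq T$. If $q(0)\in\MI_\alpha$, this holds for all $t$.

If the lemma failed for this $T$, a sequence of counterexamples with $m\to\infty$ and $\eta\to0$ would have a limit path that violates one of these two conclusions. \qed

\end{document}
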